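\documentclass[a4paper,UKenglish,cleveref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mathtools}

\newtheorem{component}[theorem]{Component}
\crefname{component}{Component}{Components}

\newcommand{\II}{\mathbb{I}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HoTT}{\mathbb{H}\textup{\textsc{ott}}}
\newcommand{\CTT}{\mathbb{C}\textup{\textsc{tt}}}
\newcommand{\Ty}{\mathsf{Ty}}
\newcommand{\Tm}{\mathsf{Tm}}
\newcommand{\Cof}{\mathsf{Cof}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Un}{\mathsf{U}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\fl}{\mathsf{fill}}
\newcommand{\fcom}{\mathsf{fcom}}
\newcommand{\coe}{\mathsf{coe}}
\newcommand{\tcoe}{\mathsf{tcoe}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\suc}{\mathsf{suc}}
\newcommand{\pred}{\mathsf{pred}}
\newcommand{\elim}{\mathsf{elim}}
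\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Sect}{\mathsf{Sec}}
\newcommand{\Set}{\mathrm{Set}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\iY}{\mathrm{Yo}}
\newcommand{\iG}{\mathrm{G}}
\newcommand{\iS}{\mathrm{S}}
\newcommand{\syn}{\mathord{\textup{\P}}}
\newcommand{\nul}{{\bigcirc}}
\newcommand{\trunc}[1]{\lVert #1\rVert}
\newcommand{\Synt}[1]{\mathbf{0}_{#1}}

\title{Eliminating the interval from cubical type theories}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Type theory}
\keywords{cubical type theory, homotopy type theory, conservativity, gluing}

\begin{document}

\maketitle

\begin{abstract}
  Cubical type theories differ from one another in the operations they allow on the interval and in the computation rules they impose strictly.
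  We show that neither choice affects what can be proved, and that the interval can be eliminated altogether: for every consistent interval theory, both the opaque and the strict cubical type theory are conservative extensions of homotopy type theory.
  This proves a folklore conjecture for theories in the style of Angiuli et al.
  It also extends Cavallo and Sattler's conservativity theorem for reversals in opaque theories to arbitrary interval operations, including connections, and to strict theories.
  The proof is a gluing argument, based on nullifying presheaves over the syntax at the contractible syntactic types.

  The same construction shows that every model of homotopy type theory is weakly equivalent to a model of strict cubical type theory with any given consistent interval theory.
  In particular, strict cubical type theory with both connections and a reversal has a model whose homotopy theory is that of spaces.
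\end{abstract}

\section{Introduction}

Homotopy type theory (HoTT) \cite{hott} obtains univalence and higher inductive types by adding axioms to Martin-L\"of's type theory.
Cubical type theories \cite{cchm,afh,abcfhl} obtain them from an interval $\II$.
An equality is represented by a path, that is, a term depending on $i : \II$, and a filling operator supplies transport and composition.
Many equations that hold only up to higher identifications in HoTT hold strictly for paths, and proof assistants such as Cubical Agda \cite{vma} make heavy use of this.

There are many cubical type theories.
One parameter is the \emph{interval theory}, the algebraic structure assumed on $\II$.
It may consist of the two endpoints alone, or it may include connections $\land$, $\lor$ and a reversal $\lnot$, as in the De Morgan algebra of Cohen, Coquand, Huber, and M\"ortberg \cite{cchm}.
A second parameter is the set of computation rules.
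A \emph{strict} theory reduces the filling operator at each type former and reduces eliminators at path constructors, while an \emph{opaque} theory has these equations only up to paths.
All of these theories interpret HoTT.
A folklore conjecture, recorded by Kraus \cite[Conjecture 6.1]{kraus}, says that they are conservative over it.
Without such a result, a cubical proof of a statement of HoTT is not known to apply in an arbitrary model of HoTT.

Cavallo and Sattler \cite{cs26} recently settled one comparison between cubical theories.
They show that adding a reversal to a self-dual interval theory is conservative, provided the type theory is opaque.
They also construct a model in spaces of the strict theory with a reversal and no connections.
Their method interprets the interval by $\II \times \II$, which produces a reversal but no connections that were not already present.
They leave open the conservativity of strict over opaque theories, as well as the existence of a model in spaces with a reversal and connections together.

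\subsection{Contributions}

We show that the interval, with everything that cubical type theory builds on it, is a conservative addition to HoTT.

The key construction turns the syntax of HoTT into cubical data.
In cubical presheaves over this syntax, the terms of a type $a$ form an object $\Tm(a)$.
This object is discrete, so identified terms are not connected by a path.
We nullify it at all objects $\Tm(k)$ with $k$ contractible and obtain a type $\widehat{a}$.
The paths in $\widehat{a}$ turn out to be governed by the identity types of $a$, and $a \mapsto \widehat{a}$ commutes with $\Sigma$ and $\Pi$.
The underlying reason is that products over $\Tm(a)$ preserve colimits.
We call a type \emph{definable} if it is merely equivalent to some $\widehat{a}$.
The definable types support all the structure of a strict cubical type theory, whatever the interval theory.
One can think of the nullification as an internal form of the localization of a category of fibrant objects \cite[Chapter 7]{cisinski}.

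\subsubsection{Conservativity over homotopy type theory}

Our main result (\cref{conservativity}) concerns any interval theory that does not prove $0 = 1$, and either the opaque or the strict type theory over it.
Let $\Gamma$ be a context of HoTT.
Then every cubical type over $\Gamma$ is equivalent to a type of HoTT, and every cubical term of a type of HoTT is identified with a term of HoTT.
It follows that any extension of one consistent interval theory by another is conservative, in both the opaque and the strict setting, and that each strict theory is conservative over its opaque counterpart (\cref{comparison}).
We allow the type formers of Cavallo and Sattler, and also a hierarchy of universes, the empty type, natural numbers, and pushouts.
Our conventions for cofibrations differ slightly from theirs; see \S\ref{sec:cofibrations} and \cref{conventions}.

The proof is by gluing, following the proofs of canonicity by Coquand, Huber, and Sattler \cite{chs} and of normalization by Sterling and Angiuli \cite{sa}.
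From the latter we take the use of a syntactic proposition and of realignment.
Induction relative to a functor into the syntax is developed by Bocquet, Kaposi, and Sattler \cite{bks}.
The closest precedent for our completion is Bocquet's strict Rezk completion \cite{bocquet-rezk}, which equips a model of HoTT with cubical structure in order to prove homotopy canonicity.
Our comparison of interpretations in \S\ref{sec:spans} adapts the span interpretation of Cavallo and Sattler \cite{cs26}, itself related to univalent parametricity \cite{tts}.
Different approaches to conservativity are proposed by Bocquet \cite{bocquet-coh} and Kraus \cite{kraus}.

\subsubsection{Models of strict cubical type theory in spaces}

Our second result (\cref{models}) is that every democratic model of HoTT is connected by a span of weak equivalences to a model of strict cubical type theory, for any consistent interval theory.
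In particular, the strict theory with a De Morgan interval has a model whose homotopy theory is that of $\infty$-groupoids.
Such models were known for the cartesian interval \cite{accrs}, for one connection \cite{cs25}, and for a reversal \cite{cs26}, and Sattler has announced one for two connections \cite{sattler}.
Unlike those constructions, ours is classical, and it does not come with a Quillen model structure.

Throughout, we use the filling operator and the diagonal cofibrations of Angiuli, Brunerie, Coquand, Harper, Favonia, and Licata (ABCHFL) \cite{abcfhl}, as Cavallo and Sattler do.
We do not treat the composition rules and face lattice specific to \cite{cchm}, nor general schemas for inductive families.

\subsection{Outline}

In \S\ref{sec:tt} and \S\ref{sec:cubical} we specify the type theories and recall weak equivalences.
In \S\ref{sec:definable} we construct the presheaf category in which we work and study its definable types.
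We interpret most of cubical type theory by definable types in \S\ref{sec:gluing}, and we relate this interpretation to the syntax of HoTT in \S\ref{sec:spans}.
Inductive types and universes need both constructions and are treated in \S\ref{sec:inductive}.
We deduce conservativity in \S\ref{sec:conservativity} and construct models in \S\ref{sec:spaces}.

\section{Type theories and models}
\label{sec:tt}

Our metatheory is classical set theory with sufficiently many Grothendieck universes.

\subsection{SOGATs and models}

We specify type theories as second-order generalized algebraic theories (SOGATs) in the sense of Uemura \cite{uemura}.
An \emph{interpretation} of a SOGAT in a presheaf category is a choice, in the internal extensional type theory, of an object for each sort and a function for each operation, satisfying the equations.
Binders are read as function types.
An interpretation extends to a structure-preserving functor on the syntax, uniquely up to isomorphism \cite[Theorem 4.8.18]{uemura}.
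It also determines a first-order model, in which contexts are presheaves and a type over $\Gamma$ is a map from $\Gamma$ to the object of types.

The \emph{heart} of a model is its restriction to the contexts obtained from the empty one by adding term variables.
A model is \emph{democratic} if it is its own heart.
We write $\Synt{T}$ for the heart of the initial model of $T$.

\subsection{Homotopy type theory}

We fix for the whole paper a number $\ell \leq \omega$ of universes and any selection of the following inductive types: the empty type, the natural numbers, suspensions, and pushouts.
The SOGAT $\HoTT$ has sorts $\Ty$ and $\Tm$ and the following structure.
\begin{enumerate}[(a)]
\item Unit, $\Sigma$, and $\Pi$ types with strict $\beta$ and $\eta$ rules, and identity types with a strict computation rule. We call this fragment the \emph{core}.
\item The selected inductive types. Their eliminators compute strictly at point constructors and up to an identification at path constructors.
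\item Tarski universes $(\Un_n,\El)$ for $n < \ell$, closed under the formers in (a) and (b), with $\El$ commuting strictly with them. For $m < n$, the universe $\Un_n$ has codes for $\Un_m$ and for the types $\El(u)$ with $u : \Un_m$.
\item Function extensionality and univalence: a product of contractible types is contractible, and $\sum_{v : \Un_n} (\El(u) \simeq \El(v))$ is contractible for each $u : \Un_n$.
\end{enumerate}

\subsection{Weak equivalences}

\begin{definition}[Kapulkin and Lumsdaine \cite{kl}]
  \label{weq}
  A morphism $F \colon \cM \to \cN$ of democratic models is a \emph{weak equivalence} if, for each context $\Gamma$ of $\cM$,
  \begin{enumerate}[(a)]
  \item every type over $F\Gamma$ is equivalent to $Fa$ for some type $a$ over $\Gamma$, and
  \item for every type $a$ over $\Gamma$, every term of $Fa$ is identified with $Ft$ for some term $t$ of $a$.
  \end{enumerate}
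\end{definition}

Weak equivalences satisfy 2-out-of-3 \cite[Corollary 3.4]{kl}.

\begin{lemma}
  \label{closed-lifting}
  A morphism of democratic models of $\HoTT$ is a weak equivalence if it satisfies the conditions of \cref{weq} in the empty context.
\end{lemma}
\begin{proof}
  Using $\Sigma$ types, we may assume that $\Gamma$ is a single closed type $g$.
  To lift a term of $Fa$, abstract over its variable, lift the resulting closed term of $F(\Pi\,g\,a)$, and apply the lift to the variable.
  Given a type $B$ over $Fg$, choose a closed type $c$ with an equivalence $e \colon Fc \simeq \Sigma\,(Fg)\,B$.
  Lift $\mathsf{fst} \circ e$ to a function $p \colon c \to g$.
  The image under $F$ of the family of homotopy fibers of $p$ is equivalent to the family of homotopy fibers of $\mathsf{fst} \circ e$, hence to $B$.
\end{proof}

\section{Cubical type theories}
\label{sec:cubical}

\subsection{The interval and cofibrations}
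\label{sec:cofibrations}

An \emph{interval theory} $\Phi$ is a finitary single-sorted algebraic theory with two distinguished constants $0$ and $1$.
It is \emph{consistent} if it does not prove $0 = 1$.
We assume this throughout, since otherwise every type of the resulting type theory is inhabited.

Cubical type theory has a sort $\II$ with the operations and equations of $\Phi$, and a sort $\Cof$ of cofibrations.
Contexts may contain interval variables and may assume that a cofibration is true.
Cofibrations are built from $\top$, $\bot$, $\cap$, $\cup$, equations $r \approx s$ between interval terms, and a quantifier $\forall i$ over $\II$, with the usual introduction and elimination rules.
The cofibration $0 \approx 1$ entails $\bot$, the quantifier distributes over $\cup$, and cofibrations that entail each other are equal.
Types and terms can be defined by cases on $\bot$ and $\cup$, and they are determined by their cases.

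These are the rules of \cite[\S3.3]{cs26} with three additions: extensionality, which is mentioned there as a variation; the uniqueness of case definitions; and the quantifier, which is needed to state the strict rule for glue types.

\subsection{Opaque cubical type theory}

Apart from these additions, $\CTT[\Phi]$ is the opaque theory of \cite[\S3.3]{cs26}, with our selection of universes and inductive types.
It extends the core by the following.
\begin{enumerate}[(a)]
\item A filling operator. Given a line of types $A(i)$, a term $r : \II$, a cofibration $P$, and a partial line $u(i) : A(i)$ defined under $P \cup i \approx r$, it returns a total line extending $u$. We write $\coe^{r \to s}$ for the value at $s$ when $P = \bot$.
\item Dependent path types $\Path$ and glue types $\Glue$, with their strict $\beta$, $\eta$, and boundary rules.
\item The selected inductive types, with path constructors valued in path types. If $m$ is the method for a path constructor, the eliminator sends the constructor to a path that is connected to $m$ by a given path $\beta$.
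\item Universes as in $\HoTT$, which are also closed under $\Path$ and $\Glue$.
\end{enumerate}
Identity types are equivalent to path types, function extensionality holds for paths, and univalence follows from the codes for glue types \cite{cchm,abcfhl,chs}.
We therefore have a translation $E \colon \HoTT \to \CTT[\Phi]$.
It is the identity on type formers and on the core, and it converts between identifications and paths in the rules for path constructors.
We fix $E$ once for the interval theory with no further operations, and use its image for every other $\Phi$.

\subsection{Strict cubical type theory}

The strict theory $\CTT_s[\Phi]$ extends $\CTT[\Phi]$ by the following rules.
\begin{description}
\item[(S1)] For $F = \Sigma, \Pi, \Path, \Glue, \Un_n$, in this order, filling in a line of $F$-types is equal to the term $t_F$ specified by ABCHFL \cite[\S2]{abcfhl}.
  We use only three properties of these terms.
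  Each $t_F$ has the boundary required of a filler.
  It applies $\fl$ only to types built by earlier formers from the arguments of $F$ and from types $\El(u)$.
  Finally, when the gluing cofibration holds along the whole line, $t_\Glue$ equals filling in the partial type.
\item[(S2)] Filling at $\NN$ commutes with $\zero$ and $\suc$.
\item[(S3)] Eliminators compute strictly at path constructors, and $\beta$ is the constant path.
\item[(S4)] Let $F$ be the identity type or an inductive type other than $\NN$.
  We regard $F$ as taking a parameter $\theta$ to a family $F(\theta)$ over an index type $D(\theta)$.
  For identity types, $\theta = (A,a)$ and $D(\theta) = A$; otherwise $D(\theta)$ is the unit type.
  There are two new symbols.
  \begin{itemize}
  \item $\fcom$ is a filling operator for the family $F(\theta)$ over $D(\theta)$, with $\theta$ fixed. The eliminator sends it to filling in the motive.
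  \item For a line $\theta$, the map $\tcoe^{r \to s} \colon F(\theta(r))(d) \to F(\theta(s))(\coe^{r \to s} d)$ is the identity when $r \approx s$ and commutes with $\fcom$.
    It sends the constructors to prescribed terms, built from constructors, $\fcom$, and filling in the parameters.
    These terms have matching boundaries and equal the constructors when $r \approx s$.
  \end{itemize}
  The value at $s$ of the filler of $u$ over a line $(\theta,d)$ is computed by $\fcom$ at $\theta(s)$, applied to $i \mapsto \tcoe^{i \to s}u(i)$ over the line $i \mapsto \coe^{i \to s}d(i)$.
\end{description}
Rule (S4) is the usual treatment of higher inductive types \cite{chm,ch,abcfhl}, with identity types regarded as an inductive family as by Cavallo and Harper \cite{ch}.
For example, $\tcoe$ sends $\mathsf{merid}(a)$ to $\mathsf{merid}(\coe^{r \to s}a)$.
It sends $\refl$ to the result of moving $\refl$ by $\fcom$ from $s$ to $r$ along $i \mapsto \coe^{i \to s}a(i)$.

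From now on, $T$ is either $\CTT[\Phi]$ or $\CTT_s[\Phi]$.

\subsection{Shapes}

A cofibration is \emph{Horn} if it is a finite conjunction of formulas $\forall i_1 \ldots \forall i_k.\ r \approx s$.
By distributivity, every cofibration is a finite union of Horn cofibrations.
A \emph{shape} is a context of interval variables and Horn hypotheses that does not entail $\bot$.
We write $\square$ for the category of shapes and substitutions.

\begin{lemma}
  \label{shapes}
  Let $\Psi$ be a shape and $\Delta$ a list of term variables over it.
  \begin{enumerate}[(a)]
  \item The empty context and $\Psi.\II$ are shapes.
  \item Interval terms, cofibrations, and entailment over $\Psi.\Delta$ are the same as over $\Psi$.
  \item If $\Psi$ entails $P \cup Q$, then it entails $P$ or it entails $Q$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Consider a category with a terminal object and a $\Phi$-algebra $I$, such that products with $I$ exist and $0 \neq 1$ at every stage.
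  We can interpret $T$ in its presheaves by sending $\II$ to $I$, $\Cof$ to the subobject classifier $\Omega$, and $\Ty$ and $\Tm$ to the terminal object.
  The quantifier distributes over unions because exponentiation by $I$ preserves colimits.
  Applying this to the opposite of the category of finitely generated free $\Phi$-algebras, we see that the empty context does not entail $\bot$.
  If $\Psi.\II$ entails $\bot$, then so does $\Psi$, by substituting $0$.
  This proves (a).

  We can now apply the same interpretation to $\square$.
  By the rules for $\approx$ and $\forall$, a shape forces a Horn cofibration exactly when it entails it.
  In particular, $\Psi$ forces its own hypotheses.
  If $\Psi.\Delta$ entails a finite union of Horn cofibrations, then by soundness $\Psi$ forces one of them, and so entails it.
  This proves (c) and the claim about entailment in (b).
  The rest of (b) follows because no operation of sort $\II$ or $\Cof$ takes a type or term as an argument, and equality at these sorts reduces to entailment.
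\end{proof}

\section{Definable types}
\label{sec:definable}

\subsection{The gluing topos}

Let $\cM$ be the initial model of $\HoTT$.
We define a category $\cC$ with two kinds of object.
A \emph{plain} object is a pair $(\Psi,\Gamma)$ of a shape and a context of $\cM$, and a morphism between plain objects is a pair of substitutions.
A \emph{cubical} object is a context $\Psi.\Delta$ of $T$ as in \cref{shapes}, and a morphism between cubical objects is a substitution.
A morphism from $\Psi'.\Delta$ to $(\Psi,\Gamma)$ is a substitution $\Psi'.\Delta \to \Psi.E\Gamma$, and there are no morphisms from plain to cubical objects.
The pair of empty contexts is terminal in $\cC$.

We work in the category $\cE$ of presheaves on $\cC$, mostly in its internal language.
Let $\syn : \Omega$ be the truth value that holds exactly at cubical objects.
Let $\II$ be the presheaf of interval terms over the shape.
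Let $\Ty$ and $\Tm$ consist of the types and terms of $\cM$ at plain objects and those of $T$ at cubical objects, with restriction given by $E$ and substitution.
We call the elements of $\Ty$ \emph{syntactic types}.
Under $\syn$, the cofibrations of $T$ form a subobject of $\Omega$, by extensionality and decomposition into Horn cofibrations.
We define $\Cof \subseteq \Omega$ to consist of the truth values that belong to this subobject under $\syn$.

\begin{lemma}
  \label{topos}
  The following hold in $\cE$.
  \begin{enumerate}[(a)]
  \item $\II$ is a $\Phi$-algebra with $0 \neq 1$, and exponentiation by $\II$ has a right adjoint.
  \item For $a : \Ty$, the product over $\Tm(a)$ preserves colimits, and every function $\Tm(a) \to \II$ is constant.
  \item For every line $a \colon \II \to \Ty$, either $\syn$ holds or $a$ is constant.
  \item $\Cof$ contains the equations of $\II$ and every truth value implied by $\syn$. It is closed under finite conjunction and disjunction and under universal quantification over $\II$ and over $\Tm(a)$.
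  \item $(\Ty,\Tm)$ carries an interpretation $\iY$ of $\HoTT$. Under $\syn$, it extends along $E$ to an interpretation of $T$. Both interpretations send each closed type or term to itself.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The product of a representable with $\II$ is represented by extending its shape.
  Likewise, the total object of $\Tm(a)$ over a representable is represented by adding a term variable.
  Products over $\II$ and $\Tm(a)$ are therefore computed by precomposition with these extensions, and they have right adjoints.
  Now (a), (b), and (d) follow from \cref{shapes}.
  Statement (c) holds because at plain objects $\Ty$ does not depend on the shape.

  Since $E$ preserves all structure, $(\cC,\Ty,\Tm)$ is a model of $\HoTT$.
  Functions out of $\Tm(a)$ are elements in an extended context, so this gives the interpretation $\iY$.
  Under $\syn$, consider a cofibration $P$ over $\Psi.\Delta$, written as a union of Horn cofibrations $P_k$.
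  By \cref{shapes}, its sieve is the union of the representable sieves $\Psi.P_k.\Delta$ for those $k$ for which $\Psi.P_k$ is a shape.
  A map from this sieve into $\Ty$, $\Tm$, or a cofibration is thus a compatible family of cases, which is the same as a type, term, or entailment under $P$.
  No operation of $T$ binds a cofibration hypothesis in an argument of another sort.
  Hence we can interpret each symbol by itself, and by induction each expression acts by substitution.
\end{proof}

\subsection{Fibrant types}

A \emph{filling structure} on a family $X$ over $\Theta$ takes a line in $\Theta$, a point $r : \II$, a cofibration $\varphi$, and a section of $X$ along the line defined on $\varphi \lor i = r$, and it returns a total section extending the given one.
We call a family with a filling structure \emph{fibrant}, or a family of \emph{types}.
We write $x \sim y$ for path types and $=$ for strict equality.
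Contractibility, propositions, and equivalences are defined using paths.
An \emph{extension operation} on an object extends each element defined on a cofibration to a total element.

Let $\Set_0 \subseteq \Set_1 \subseteq \cdots \subseteq \Set_\omega$ be Hofmann--Streicher universes in $\cE$, with $\cC$ small relative to the first.
\Cref{topos}(a) and (d) are the hypotheses of the following standard results.

\begin{proposition}[{\cite[\S3]{abcfhl}, \cite{op,lops,gss}}]
  \label{ambient}
  \leavevmode
  \begin{enumerate}[(a)]
  \item Fibrant families are closed under $\Sigma$, $\Pi$, path types, glue types, and products over a fixed object. The unglue map is an equivalence.
  \item A type is contractible if and only if it has an extension operation. A family with an extension operation on its fibers is fibrant.
  \item There is an object $\cU$ such that maps $\Theta \to \cU$ in $\cE$ correspond bijectively to families $\Theta \to \Set_\omega$ with a filling structure. It is fibrant and univalent, as are its subobjects $\cU_n$ lying over $\Set_n$.
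  \item (Realignment.) If a family in $\Set_n$ is isomorphic over a subobject to another such family, then the second family and the isomorphism extend to the whole base. If a fibrant family has a second filling structure over a cofibration, then this structure extends to the whole base.
  \end{enumerate}
\end{proposition}

Part (c) is an external statement, so we define an operation into $\cU$ by giving a filling structure on its generic instance.
We choose all such operations to preserve each $\Set_n$.
This is possible whenever they do so up to isomorphism, by realigning successively over the subobjects of small inputs.
In homotopical arguments, variables ranging over non-fibrant objects such as $\Ty$ are held fixed.

We also use initial algebras for internal signatures of operations and equations.
These exist, being initial models of infinitary essentially algebraic theories, and they lie in $\Set_n$ when the signature does.
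They are stable under reindexing, which is a left adjoint on algebras.
Their induction principle says that every displayed algebra has a section commuting with the operations.

\subsection{Nullification}

Let $(B_k)_{k : K}$ be a fixed family of pointed objects.
A type $X$ is \emph{$B$-null} if each constant map $X \to X^{B_k}$ is an equivalence.
For an object $Z$, let $LZ$ be the initial object equipped with
\begin{itemize}
\item a map $\eta \colon Z \to LZ$,
\item a filling structure, and
\item for each $f \colon B_k \to LZ$, a point $\mathsf{hub}(f)$ and paths $\mathsf{hub}(f) \sim f(b)$ for $b : B_k$.
\end{itemize}
This is the usual nullification \cite{rss,chm,su}.
The type $LZ$ is $B$-null, since $\mathsf{hub}$ is a section of the constant map and evaluation at the base point is a retraction.
In a family of $B$-null types, a section over the base of a cone on $B_k$ extends over the cone: transport it to the apex and contract it there.
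So a family of $B$-null types over $LZ$ with a section along $\eta$ is a displayed algebra, and it follows that restriction of sections along $\eta$ is an equivalence.
The $B$-null types include the propositions and are closed under $\Sigma$, path types, and products over arbitrary objects.
If a family $Z$ has coercions $\coe^{r \to s}$, equal to the identity for $r = s$, then so does $LZ$ by functoriality.
Together with filling in each fiber, this makes $LZ$ a fibrant family \cite[\S2.7]{abcfhl}.

We need two instances.
For the single object $1 + 1$, we get the propositional truncation $\trunc{Z}$, to which the word \emph{merely} refers.
For the objects $\Tm(k)$, where $k$ ranges over syntactic types equipped with a term witnessing their contractibility, we write $\nul Z$ for $LZ$ and say simply \emph{null}.

\begin{lemma}
  \label{existence}
  If $\trunc{Z}$ has a global element, then so does $Z$.
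\end{lemma}
\begin{proof}
  The image of $Z \to 1$ is an algebra for the signature of $\trunc{Z}$, so it has a global element.
  Thus $Z$ is inhabited at the terminal object of $\cC$.
\end{proof}

The next lemma is the source of all our closure properties.
Products over representable types play a related role in the sheaf models of Coquand, H\"ofer, and Sattler \cite{chs26}.

\begin{lemma}
  \label{commutation}
  Let $L$ be $\nul$ or $\trunc{-}$, let $a : \Ty$, and let $Z$ be a family over $\Tm(a)$.
  Let $Y$ be a family of $B$-null types over $\prod_t LZ(t)$.
  Every section of $Y$ along $\prod_t Z(t) \to \prod_t LZ(t)$ extends to a section of $Y$.
  In particular, $\prod_t \trunc{Z(t)}$ implies $\trunc{\prod_t Z(t)}$.
\end{lemma}
\begin{proof}
  We work externally, over the object of all parameters of the statement.
  Write $\Pi$ for the product over $\Tm(a)$, and put $W = LZ$.
  Since $\Pi$ preserves colimits, the induced functor from objects over $W$ to objects over $\Pi W$ has a right adjoint.
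  So there is a family $Y'$ over $W$ whose sections along any map $V \to W$ correspond naturally to sections of $Y$ along $\Pi V \to \Pi W$.
  It suffices to make $Y'$ a displayed algebra.
  Let $V$ now be the total object of $Y'$, and let $\varepsilon$ be the resulting section of $Y$ along $\Pi V \to \Pi W$.
  We describe the transposes of the required methods.

  For $\eta$, we use the given section.

  For filling, we are given points $r(t)$ and $s(t)$, cofibrations $\varphi(t)$, and partial lines $u(t)$ in $V(t)$.
  By \cref{topos}, $r$ and $s$ are constant and $\varphi' = \forall t.\,\varphi(t)$ is a cofibration.
  The fillers in $W(t)$ assemble into a line in $\Pi W$, and $\varepsilon$ gives a section of $Y$ along this line on $\varphi' \lor i = r$.
  We fill in $Y$ and evaluate at $s$.
  The boundary equation must hold on the subobject where $\varphi \lor r = s$.
  Since $\Pi$ preserves unions, its transpose must hold where $\varphi' \lor r = s$, and it does.

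  For hubs, we are given indices $k(t)$ and maps $f(t) \colon B_{k(t)} \to V(t)$.
  We have $\prod_t B_{k(t)} \cong B_{k'}$ for some $k'$.
  For $\nul$, take for $k'$ the syntactic product, which is contractible by function extensionality.
  For truncation, use that $\Pi$ preserves $1 + 1$.
  The hubs and their paths assemble into a cone on $B_{k'}$ in $\Pi W$, and $\varepsilon$ gives a section of $Y$ over the base of this cone.
  We extend the section over the cone.
  Since interval arguments are constant in $t$, this supplies the methods both for the hub and for its paths.
\end{proof}

\begin{definition}
  A map $f \colon Z \to X$ from an object to a null type is a \emph{completion} if the induced map $\nul Z \to X$ is an equivalence.
  Equivalently, restriction along $f$ is an equivalence on the sections of every family of null types.
  For $a : \Ty$, we write $\widehat{a} = \nul\Tm(a)$.
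\end{definition}

\begin{lemma}
  \label{completions}
  Let $f \colon Z \to X$ be a completion.
  \begin{enumerate}[(a)]
  \item Every $x : X$ is merely connected by a path to some $f(z)$.
  \item Let $X'$ be a family of null types over $X$, with completions $f'_z \colon Z'(z) \to X'(fz)$. Then $\sum_Z Z' \to \sum_X X'$ is a completion.
  \item If moreover $Z = \Tm(a)$, then there is a completion $\prod_Z Z' \to \prod_X X'$ whose composite with restriction along $f$ is homotopic to $\prod_z f'_z$.
  \item If $k : \Ty$ is contractible, so is $\widehat{k}$. A syntactic equivalence $a \simeq b$ induces an equivalence $\widehat{a} \simeq \widehat{b}$.
  \item Under $\syn$, every type is null and $\eta \colon \Tm(a) \to \widehat{a}$ is an equivalence of types.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (a) holds because propositions are null.
  For (b), curry and restrict first along $f$ and then along each $f'_z$.
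  For (c), the map $\prod_z f'_z$ is a completion by \cref{commutation}, and restriction along $f$ is an equivalence.

  For (d), the map $\eta \colon \Tm(k) \to \widehat{k}$ is homotopic to a constant, and hence so is the identity of $\widehat{k}$.
  Similarly, for $t : \Tm(a)$, the map $(t',p) \mapsto \eta(t')$ on $\Tm(\sum_{t'} \Id(t,t'))$ is homotopic to a constant.
  So identified terms have path-connected images in $\widehat{a}$, and mutually inverse syntactic functions induce mutually inverse maps.

  For (e), the filling operator of $T$ makes $\Tm$ fibrant under $\syn$, and each $\Tm(k)$ is then a contractible type.
\end{proof}

The family $\Tm$ is not fibrant outside $\syn$, but two constructions on it are.

\begin{lemma}
  \label{fibrancy}
  The operations $a \mapsto \widehat{a}$ for $a : \Ty$, and $(a,X) \mapsto \prod_{t : \Tm(a)} X(t)$ for $X \colon \Tm(a) \to \cU$, lift to $\cU$.
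\end{lemma}
\begin{proof}
  Under $\syn$, both families have a filling structure because $\Tm$ has one.
  Along a line on which $a$ is constant, we can fill using the constructor of $\widehat{a}$, or pointwise in $X$, respectively.
  In this second case we add the face $\syn$ to the filling problem and prescribe the first filler there.
  The two cases then agree on their overlap, and they are exhaustive by \cref{topos}(c).
\end{proof}

\subsection{Descent}

\begin{definition}
  A type $X : \cU$ is \emph{definable} if $\trunc{\sum_{a : \Ty} (\widehat{a} \simeq X)}$ holds.
  It is \emph{$n$-definable} if $\trunc{\sum_{u : \Tm(\Un_n)} (\widehat{\El(u)} \simeq X)}$ holds.
  We write $\cD$ and $\cD_n$ for the corresponding subtypes of $\cU$.
\end{definition}

These predicates are fibrant in $X$, since we can coerce the equivalence while holding $a$ or $u$ fixed.
So $\cD$ and $\cD_n$ are univalent universes of null types.

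\begin{lemma}[Descent]
  \label{descent}
  The type $\cD$ is null.
\end{lemma}
\begin{proof}
  Let $k : \Ty$ be contractible.
  The path types of $\cD$ are types of equivalences between null types, so they are null.
  Hence the constant map $\cD \to \cD^{\Tm(k)}$ is an embedding, and it suffices to show that each $N \colon \Tm(k) \to \cD$ is merely in its image.
  By \cref{commutation}, we may assume given $b \colon \Tm(k) \to \Ty$ with equivalences $\widehat{b(t)} \simeq N(t)$.
  Let $c$ be the syntactic product of $b$.
  For each $t$, evaluation at $t$ is a syntactic equivalence $c \simeq b(t)$, so $\widehat{c} \simeq N(t)$ by \cref{completions}(d).
  By univalence, $N$ is homotopic to the constant family $\widehat{c}$.
\end{proof}

\begin{lemma}
  \label{paths}
  Let $f \colon \Tm(a) \to X$ be a completion.
  There are completions $\Tm(\Id(t,t')) \to (ft \sim ft')$ that send $\refl$ to the constant path, up to a path.
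\end{lemma}
\begin{proof}
  Fix $t$.
  By descent, the family $t' \mapsto \widehat{\Id(t,t')}$ extends along $f$ to a family $N \colon X \to \cD$.
  By \cref{completions}(b), $\sum_x N(x)$ is a completion of $\Tm(\sum_{t'} \Id(t,t'))$, so it is contractible.
  The image of $\refl$ in $N(ft)$ therefore induces equivalences $(ft \sim x) \simeq N(x)$.
\end{proof}

\begin{corollary}
  \label{closure}
  The definable types include the unit type and are closed under $\Sigma$, $\Pi$, and path types.
  The same holds for the $n$-definable types.
\end{corollary}
\begin{proof}
  Each claim is a proposition.
  For $\Sigma$ and $\Pi$, we may thus choose a completion $f \colon \Tm(a) \to X$ of the base.
  By \cref{commutation}, we may also choose $b \colon \Tm(a) \to \Ty$ and completions $\Tm(b(t)) \to X'(ft)$ of the fibers.
  Now apply \cref{completions}(b) and (c).
  A dependent path type is equivalent to a non-dependent one, whose endpoints we may take in the image of $f$; then apply \cref{paths}.
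  The unit type is covered by \cref{completions}(d).
  For $n$-definability, choose codes throughout.
\end{proof}

\section{The gluing interpretation}
\label{sec:gluing}

We now begin to define an interpretation $\iG$ of $T$ in $\cE$.
Its types are definable, and under $\syn$ it agrees with the syntactic interpretation of \cref{topos}(e).

\subsection{Sorts and negative types}

Under $\syn$, each $A : \Ty$ gives an element $\Tm(A) : \cU$ with the syntactic filling structure.
\Cref{completions}(e) gives a witness $w_A$ that it is definable.

\begin{component}[$\iG$, sorts]
  We interpret $\II$, $\Cof$, and their operations by those of $\cE$.
  We interpret types by the object
  \[
    \Ty^* = \{\, (X,w) : \cD,\ A \colon \syn \to \Ty \mid \syn \Rightarrow (X,w) = (\Tm(A),w_A) \,\},
  \]
  terms of $(X,w,A)$ by elements of $X$, and $\fl$ by the filling structure of $X$.
  Under $\syn$, the projection $\Ty^* \to \Ty$ is an isomorphism.
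\end{component}

\begin{lemma}
  \label{align}
  Let $X$ be a fibrant family of definable types over $\Theta$, and let $\psi$ be a cofibration on $\Theta$ implied by $\syn$.
  Suppose that over $\psi$ we have a map $X'$ into $\Ty^*$ and an isomorphism $X \cong X'$ of underlying families.
  Then $X'$ and the isomorphism extend to $\Theta$.
  We may choose for the extension any filling structure that restricts to that of $X'$.
\end{lemma}
\begin{proof}
  Realign the family and, unless one is prescribed, the filling structure.
  The result is classified by a map into $\cU$ that extends the one underlying $X'$.
  Definability is an inhabited proposition, so the witness given over $\psi$ extends.
\end{proof}

\begin{component}[$\iG$, unit, $\Sigma$, $\Pi$, and path types]
  The corresponding types of $\cE$ are definable by \cref{closure}.
  Under $\syn$ they are isomorphic to the syntactic ones, by the $\beta$ and $\eta$ rules.
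  We apply \cref{align} with $\psi = \syn$ and obtain the introduction and elimination forms from the isomorphism.

  In the strict theory, we treat the formers in order and choose the filling structure given by $t_F$.
  This term has a meaning because it applies $\fl$ only to types that are already interpreted.
  Under $\syn$ it is the syntactic filling operator, by (S1).
  Thus (S1) holds in $\iG$ by construction.
\end{component}

\begin{component}[$\iG$, glue]
  The glue type of $\cE$ for a base $X$, cofibration $\varphi$, and partial type $X'$ is equivalent to $X$, hence definable.
  It is isomorphic to $X'$ under $\varphi$ and to the syntactic glue type under $\syn$, and these isomorphisms agree when both hold.
  We apply \cref{align} with $\psi = \syn \lor \varphi$.
  In the strict theory we choose the filling structure $t_\Glue$, which restricts correctly over $\varphi$ by the last property in (S1).
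\end{component}

\begin{lemma}
  \label{glued-universe}
  The object $\Ty^*$ is a type, and the projection $\Ty^* \to \cD$ is an equivalence.
  The same holds for the subobject $\Ty^*_n$ lying over $\Set_n$.
\end{lemma}
\begin{proof}
  As for any universe, closure under glue types makes $\Ty^*$ fibrant and univalent \cite[\S2.12]{abcfhl}.
  The projection is therefore an embedding, and it remains to reach each $\widehat{a}$.
  Glue $\widehat{a}$ in $\cU_0$ along the equivalence $\Tm(a) \simeq \widehat{a}$ given under $\syn$, and extend the witness $w_a$.
\end{proof}

\subsection{Resolutions}

Inductive types will first be obtained with computation rules that hold only up to paths.
We make these rules strict by a cofibrant replacement, elaborating on Swan's construction of identity types \cite{swan}.

An \emph{algebra} is a family $H$ over an object $D$ together with a map $c \colon C \to \sum_D H$ from a given object $C$, lying over a given map $C \to D$.
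Optionally, it also has an endomap $\suc$ of $\sum_D H$, or a filling structure $\fcom$ on $H$ over $D$.
A \emph{displayed algebra} is a family $Y$ over $\sum_D H$ with a lift of this structure.
A section of $Y$ is \emph{strict} if it commutes with the structure.
When $Y$ is fibrant, a \emph{weak section} is a section with paths witnessing that it commutes with $c$ and $\suc$.
Nothing is required of a weak section at $\fcom$.

\begin{lemma}
  \label{resolution}
  Let $\chi$ be $\syn$ or $\bot$.
  For each algebra $H$, there is a strict morphism of algebras $H^\sharp \to H$ whose fibers have an extension operation and are singletons under $\chi$, with the following properties.
  \begin{enumerate}[(a)]
  \item A displayed algebra over $H^\sharp$ has a strict section if its fibers have an extension operation and are singletons under $\chi$.
  \item Let $Y$ be a fibrant displayed algebra over $H^\sharp$ with a weak section $s'$.
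    Let $\psi$ be a cofibration implied by $\chi$, under which $s'$ is strict with constant paths.
    Then there is a strict section $s$ with a homotopy $s \sim s'$ that is constant under $\psi$ and restricts along $c$ to the given paths.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $X$ be the initial displayed algebra over $H$ whose fibers have an extension operation and are singletons under $\chi$.
  Put $H^\sharp = \sum_H X$.
  Then (a) is the induction principle of $X$.
  For (b), consider the family
  \[
    Y'(z) = \{\, y : Y(z),\ p : y \sim s'(z) \mid p \text{ is constant under } \psi \,\}.
  \]
  Its fibers are singletons under $\psi$.
  They have an extension operation because the type of pairs $(y,p)$ is contractible.
  We lift the structure of $Y$ to $Y'$.
  Along $c$, we use the paths of the weak section.
  For $\suc$, we apply its lift in $Y$ to $p$ and compose with the path of the weak section, prescribing the constant path under $\psi$.
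  For $\fcom$, the lift in $Y$ gives a line $y(i)$ over a line $z(i)$.
  We fill in the family $y(i) \sim s'(z(i))$, extending the given paths and again prescribing the constant path under $\psi$.
  These prescriptions are valid because $s'$ is strict under $\psi$.
  By (a), $Y'$ has a strict section, whose components are $s$ and the homotopy.
\end{proof}

\subsection{Inductive algebras}

Let $F$ be the identity type or one of the selected inductive types, and let $\theta$ be a parameter for $F$ in $\Ty^*$.
The constructors of $F$ describe an algebra structure, without $\fcom$, on a family over $D(\theta)$.
We take $C = 1$ for identity types, $C = 0$ for the empty type, and $C = 1$ together with $\suc$ for $\NN$.
For the pushout of $X_0 \leftarrow X \to X_1$, we take for $C$ the strict double mapping cylinder, a quotient of $X_0 + (X \times \II) + X_1$.
Suspensions are the case $X_0 = X_1 = 1$.

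An algebra valued in $\Ty^*$ is \emph{inductive} if every displayed algebra valued in $\Ty^*$ has a contractible type of weak sections.
Inductive algebras are homotopy-initial, so by univalence they form a proposition \cite{ags,sojakova}.

\begin{lemma}
  \label{realize}
  If an inductive algebra exists for every parameter $\theta$, then $\iG$ extends to $F$, and $F(\theta)$ is interpreted by an inductive algebra.
\end{lemma}
\begin{proof}
  By hypothesis and \cref{glued-universe}, the type of inductive algebras valued in $\Ty^*_0$ is contractible.
  Under $\syn$, the syntactic $F(\theta)$ is an element of this type, and we extend it to a total element $H$.
  If (S4) applies, we also give $H$ a filling structure $\fcom$ that extends the syntactic one, using realignment.
  Form $H^\sharp$ with $\chi = \syn$.
  It is fibrant and equivalent to $H$, hence definable and inductive, and under $\syn$ it is isomorphic to the syntactic type.
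  We interpret $F(\theta)$ by $H^\sharp$, using \cref{align}.

  \emph{The eliminator.}
  A motive and methods form a displayed algebra, in which $\fcom$, if present, lifts to filling in the motive.
  In the strict theory, the syntactic eliminator is a strict section under $\syn$.
  We extend it to a total weak section by contractibility, and apply \cref{resolution}(b) with $\psi = \syn$.
  In the opaque theory, the syntactic eliminator sends a path constructor with method $m$ to a path $m'$ with $\beta : m' \sim m$.
  We first extend the pair $(m',\beta)$ from $\syn$, using contractibility of singletons, and then proceed in the same way with $m'$ as the method.

  \emph{Rule (S4).}
  Given a line $\theta$ and $r, s : \II$, consider the family $(d,z) \mapsto F(\theta(s))(\coe^{r \to s}d)$ over the total object of $F(\theta(r))$.
  The prescribed terms and $\fcom$ make it a displayed algebra.
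  It has a strict section under $\syn \lor r = s$, given by the syntactic $\tcoe$ and by the identity.
  We extend this to a weak section and apply \cref{resolution}(b) to define $\tcoe$.
  The last clause of (S4) now describes a filling structure on $F$ that is syntactic under $\syn$.
  We use it in place of the previous one.
  This does not affect the underlying family or the eliminator.

  \emph{Rule (S2).}
  The eliminator gives a map $\pred \colon H^\sharp \to H^\sharp$ with $\pred(\suc(n)) = n$.
  Let $Y(n)$ be the object of functions that assign a filler, syntactic under $\syn$, to each filling problem $(r,\varphi,u)$ in $H^\sharp$ with $u(r) = n$.
  It is a singleton under $\syn$.
  It has an extension operation, since a partial filler can be added to the problem as another face.
  We make $Y$ a displayed algebra.
  At $\zero$, we prescribe the constant filler when $u$ is constantly $\zero$.
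  At $\suc(n)$, given $h : Y(n)$, we put $u' = \pred \circ u$ and prescribe the filler $\suc \circ h(r,\varphi,u')$ when $u = \suc \circ u'$.
  In both cases we also prescribe the syntactic filler under $\syn$, which is compatible by (S2).
  The two conditions together form a cofibration by \cref{topos}(d), so we can extend to a total filler.
  \Cref{resolution}(a) gives a strict section of $Y$.
  Evaluating it at $u(r)$ gives a filling structure that commutes with $\zero$ and $\suc$, which we use in place of the previous one.
\end{proof}

\begin{component}[$\iG$, identity types]
  The family $x' \mapsto (x \sim x')$ with the constant path is an inductive algebra, since its total type is contractible.
  We apply \cref{realize}.
  The resulting identity types are equivalent to path types.
\end{component}

\section{Spans}
\label{sec:spans}

The interpretation $\iG$ will tell us that the image of a type $a$ of $\HoTT$ is equivalent to some $\widehat{b}$.
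It does not tell us that we may take $b = a$.
For this we construct an interpretation $\iS$ of $\HoTT$ in the category of spans in $\cE$, whose projections are $\iY$ and $\iG E$.
In this section we define it on the core.

\begin{definition}
  A \emph{correspondence} between $a : \Ty$ and $X : \Ty^*$ consists of a family $R \colon \Tm(a) \times X \to \cU$, an equivalence $e \colon \widehat{a} \simeq X$, and equivalences $R(t,x) \simeq (e(\eta t) \sim x)$.
\end{definition}

By univalence, the type of correspondences is equivalent to $\widehat{a} \simeq X$.
To give a correspondence, it suffices to give a completion $f \colon \Tm(a) \to X$ and a family equivalent to its \emph{graph} $(t,x) \mapsto (ft \sim x)$.
Each type $\sum_x R(t,x)$ is contractible, and each $R(t,x)$ is definable.

\begin{component}[$\iS$, sorts]
  The apex of the span of types consists of triples $(a,X,R)$ with $R$ a correspondence.
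  The apex of the span of terms over such a triple consists of triples $(t,x,r)$ with $r : R(t,x)$.
  In these situations we say that $a$ and $X$, or $t$ and $x$, are \emph{related}.
\end{component}

As in \cite[\S5]{cs26}, interpreting an operation now amounts to relating its two interpretations at related arguments.
A related pair of families over $(a,X,R)$ consists of $b \colon \Tm(a) \to \Ty$, $X' \colon X \to \Ty^*$, and a correspondence $R'_r$ between $b(t)$ and $X'(x)$ for each $r : R(t,x)$.
Taking $(x,r)$ to be the center of contraction gives completions $f'_t \colon \Tm(b(t)) \to X'(ft)$.

\begin{component}[$\iS$, unit, $\Sigma$, and $\Pi$ types]
  We use the trivial relation on the unit type, and the relations
  \[
    R_\Sigma((t,t'),(x,x')) = \sum_{r : R(t,x)} R'_r(t',x'),
    \qquad
    R_\Pi(h,g) = \prod_{t : \Tm(a)} \prod_{x : X} \prod_{r : R(t,x)} R'_r(ht,gx).
  \]
  The second lies in $\cU$ by \cref{fibrancy}.
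  The first is equivalent to the graph of the completion in \cref{completions}(b).
  Contracting $(x,r)$ shows that the second is equivalent to $\prod_t (f'_t(ht) \sim g(ft))$, hence to the graph of the completion in \cref{completions}(c).
  We interpret the term formers by pairing, projection, abstraction, and application, and the $\beta$ and $\eta$ rules hold strictly.
\end{component}

\begin{component}[$\iS$, identity types]
  Let $r : R(t,x)$ and $r' : R(t',x')$.
  Conjugating the completion of \cref{paths} by $r$ and $r'$ gives a completion from $\Tm(\Id(t,t'))$ to the identity type of $x$ and $x'$.
  For $t = t'$ and $x = x'$, its graph $R_{r,r'}$ satisfies
  \begin{equation}
    \label{refl-related}
    R_{r,r'}(\refl,\refl) \simeq (r \sim r').
  \end{equation}
  The constant path at $r$ thus relates the two reflexivities.
  For fixed $(t,x,r)$, this makes the graph an algebra with $C = 1$, indexed by $(t',x',r')$ and the two identifications.
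  We replace it by its resolution with $\chi = \bot$, which is an equivalent family.

  For the eliminator, suppose given related motives and methods.
  Let $N(t',p,x',r',q,w)$ be the type of witnesses relating the two eliminators at identifications $p$ and $q$ related by $w$.
  The witness for the methods makes $N$ a displayed algebra.
  For fixed $(t',p)$, the remaining variables range over a contractible type.
  So sections of $N$ are equivalent to sections of a family of definable types over $\Tm(\sum_{t'} \Id(t,t'))$.
  By descent, this family is homotopic to a constant one, whose value is null.
  Hence evaluation at reflexivity is an equivalence, and $N$ has a weak section.
  \Cref{resolution}(b) gives a strict section, which interprets the eliminator and its computation rule.
\end{component}

By a list of \emph{parameters} we mean a list of type families and terms, each specified in the core in terms of its predecessors.

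\begin{lemma}[Transfer]
  \label{transfer}
  \leavevmode
  \begin{enumerate}[(a)]
  \item Every list of parameters in $\Ty^*$ is merely related to a list in $\Ty$, and we may prescribe a related initial segment. Families of $n$-definable types can be related to families of the form $\El(u)$ with $u : \Tm(\Un_n)$.
  \item Let $P$ be a type formed in the core from some parameters, with interpretations $P : \Ty$ and $P^* : \Ty^*$ at related parameters. There is a correspondence between $P$ and $P^*$. In particular, $P^*$ is inhabited if $\Tm(P)$ is, and if $P^*$ is contractible then any two elements of $\Tm(P)$ and $P^*$ are related.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (b) is the interpretation $\iS$ of the core.
  We prove (a) one entry at a time.
  A term with free variables is an element of a $\Pi$ type, so it is merely related to a syntactic term by \cref{completions}(a).
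  For a family $X'$ over $(a,X,R)$, \cref{commutation} merely gives $b \colon \Tm(a) \to \Ty$ with equivalences $\widehat{b(t)} \simeq X'(ft)$.
  We transport these along each $r : R(t,x)$ and take graphs.
  The same argument applies with codes in place of types.
\end{proof}

\section{Inductive types and universes}
\label{sec:inductive}

\subsection{Inductive types}

Let $F$ be one of the selected inductive types.
Since identity and path types in $\Ty^*$ are equivalent, we can express algebras and weak sections using identity types, by the conversion used to define $E$.
They are then described by types of the core: a type $\Alg(\theta,H)$ of algebra structures on $H$, and a type $\Sect(Y,m)$ of weak sections of a motive $Y$ with methods $m$.
An element of $\Sect(Y,m)$ consists of a function $h$, identifications between the values of $h$ at the point constructors and their methods, and an identification for the path constructor if there is one.
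The type of the last component involves the preceding identifications.
We define it by identity elimination, so that it reduces to the type of the path computation rule when they are reflexivities.
For the algebra $F(\theta)$, the theory $\HoTT$ proves that $\Sect(Y,m)$ is contractible \cite{ags,sojakova}.

\begin{lemma}
  \label{inductive-exists}
  Let $\theta$ and $\theta^*$ be related parameters.
  There is an inductive algebra $H$ for $\theta^*$ and a correspondence between $F(\theta)$ and $H$ that relates their algebra structures.
\end{lemma}
\begin{proof}
  By \cref{glued-universe}, choose $H : \Ty^*$ equivalent to $\widehat{F(\theta)}$, and take the graph.
  \Cref{transfer}(b) for $\Alg$ gives an algebra structure on $H$ related to the syntactic one.
  By \cref{transfer}(a), each motive and list of methods over $H$ is merely related to a syntactic one.
  Contractibility of $\Sect$ is a proposition, and it transfers by \cref{transfer}(b).
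\end{proof}

\begin{component}[$\iG$, inductive types]
  The existence of an inductive algebra is a proposition.
  It holds for every parameter by \cref{transfer}(a) and \cref{inductive-exists}, so we can apply \cref{realize}.
  If the parameters are $n$-definable, then so is the result, since $\Un_n$ is closed under $F$.
\end{component}

\begin{component}[$\iS$, inductive types]
  The interpretation of $F(\theta^*)$ under $\iG$ is inductive, so it is connected by a path of algebras to the algebra of \cref{inductive-exists}.
  Transport gives a correspondence $R$ with $F(\theta)$ that relates the algebra structures, and we may take $R$ to be a graph.
  The witnesses for the point constructors make $R$ itself an algebra.
  Here $C$ is the object of related arguments of the non-recursive point constructors, and $\suc$ is present in the case of $\NN$.
  We replace $R$ by its resolution $R^\sharp$ with $\chi = \bot$, and carry the witness for the path constructor across the equivalence $R^\sharp \simeq R$.

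  Now suppose given related motives and methods.
  On each side, the eliminator with reflexivities and its path computation rule is an element of $\Sect$.
  These two elements are related, by \cref{transfer}(b).
  Let $N(z,z^*,r)$ be the type of witnesses relating $\elim(z)$ and $\elim(z^*)$ over $r : R^\sharp(z,z^*)$.
  The witnesses for the point methods make $N$ a displayed algebra over $R^\sharp$.
  The witness relating the two elements of $\Sect$ consists of a section $h$ of $N$, witnesses relating the reflexivities, and a witness $v$ relating the last components.
  By \eqref{refl-related}, the first two parts form a weak section of $N$.
  \Cref{resolution}(b) gives a strict section $h'$, which interprets the eliminator and its point computation rules.

  If $F$ has a path constructor, we must also relate the path computation rules.
  The homotopy $h' \sim h$ restricts to the given paths at the point constructors.
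  It therefore gives a path of weak sections from $h'$, with the witnesses interpreting $\refl$, to the weak section above.
  We transport $v$ back along this path.
  Since $\iS$ validates the strict computation rule for identity types, the result has the required type.
\end{component}

\subsection{Universes}

\begin{lemma}
  \label{universe-completion}
  The map $u \mapsto \widehat{\El(u)}$ is a completion $\Tm(\Un_n) \to \cD_n$.
\end{lemma}
\begin{proof}
  By descent, the map extends to $e \colon \widehat{\Un_n} \to \cD$, which factors through $\cD_n$ by \cref{completions}(a).
  Every element of $\cD_n$ is merely of the form $\widehat{\El(u)}$.
  So it suffices to show that the fiber $\sum_x (\widehat{\El(u)} \simeq e(x))$ is contractible for each $u$.
  By \cref{transfer}(b) for the type of equivalences and \cref{completions}(b), this fiber is a completion of $\Tm(\sum_v (\El(u) \simeq \El(v)))$.
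  The syntactic type here is contractible by univalence, so \cref{completions}(d) applies.
\end{proof}

\begin{component}[$\iG$, universes]
  Let $\Un_n^*$ consist of an element $X : \Ty^*_n$, a witness $w$ that $X$ is $n$-definable, and a code $u \colon \syn \to \Tm(\Un_n)$.
  We require that, under $\syn$, $X$ is $\El(u)$ and $w$ is the witness given by $u$.
  We interpret $\El$ by the first projection.

  Every type former preserves $\Ty^*_n$ and $n$-definability.
  We obtain its code by extending the witness from $\syn$, or from $\syn \lor \varphi$ in the case of glue types.
  The equations for $\El$ then hold by construction.
  As $\Un_n^*$ is closed under glue types, the proof of \cref{glued-universe} shows that it is a type equivalent to $\cD_n$.
  By \cref{universe-completion}, it is definable, and it is $m$-definable for $n < m < \ell$.
  It is isomorphic to an element of $\Set_{n+1}$, and under $\syn$ it is isomorphic to $\Tm(\Un_n)$.
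  We apply \cref{align}, choosing the filling structure $t_{\Un_n}$ in the strict theory.
  The codes for smaller universes and their types are again obtained by extending witnesses.
\end{component}

\begin{component}[$\iS$, universes]
  We relate $u : \Tm(\Un_n)$ and $X : \Un_n^*$ by the type of correspondences between $\El(u)$ and $\El(X)$ whose family is valued in $\cU_n$.
  This type lies in $\cU_{n+1}$ by \cref{fibrancy}.
  It is equivalent to $\widehat{\El(u)} \simeq \El(X)$, hence to the graph of the completion in \cref{universe-completion}.
  We interpret $\El$ by the inclusion into all correspondences.
  We interpret each code by the correspondence already assigned to its type former, which is valued in $\cU_n$ when its inputs are.
  The equations for $\El$ hold by construction.
\end{component}

\begin{component}[$\iS$, axioms]
  Function extensionality and univalence assert that certain types are contractible.
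  The interpretations of these assertions under $\iG E$ are inhabited propositions, so the two interpretations of each axiom are related.
\end{component}

We have now treated every symbol of the two theories.

\begin{theorem}
  \label{interpretations}
  There is an interpretation $\iG$ of $T$ in $\cE$ whose types are definable and which agrees under $\syn$ with the syntactic interpretation.
  There is an interpretation $\iS$ of $\HoTT$ in spans in $\cE$, with projections $\iY$ and $\iG E$, whose types are correspondences.
\end{theorem}

\section{Conservativity}
\label{sec:conservativity}

\begin{theorem}[Conservativity over HoTT]
  \label{conservativity}
  For every consistent interval theory $\Phi$, the translation $E$ induces weak equivalences
  \[
    \Synt{\HoTT} \longrightarrow \Synt{\CTT[\Phi]}
    \qquad\text{and}\qquad
    \Synt{\HoTT} \longrightarrow \Synt{\CTT_s[\Phi]}.
  \]
\end{theorem}
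\begin{proof}
  By \cref{closed-lifting}, it suffices to lift closed types and terms.
  Global elements of $\Ty$ and $\Tm$ are closed types and terms of $\HoTT$.
  Elements defined on $\syn$ are closed types and terms of $T$, and restriction to $\syn$ applies $E$.
  Under $\syn$, functions, paths, and equivalences between the types $\Tm(A)$ are given by terms of the corresponding types of $T$.

  Let $B$ be a closed type of $T$.
  Then $\iG(B)$ is a global definable type that restricts to $\Tm(B)$ under $\syn$.
  By \cref{existence}, there are a closed type $a$ of $\HoTT$ and a global equivalence $\widehat{a} \simeq \iG(B)$.
  Restricting to $\syn$ and using \cref{completions}(e), we get a term of $Ea \simeq B$ in $T$.

  Let $a$ be a closed type of $\HoTT$, and let $t$ be a closed term of $Ea$ in $T$.
  The correspondence $\iS(a)$ gives a global completion $f \colon \Tm(a) \to \iG(Ea)$.
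  Under $\syn$ it is an equivalence, by \cref{completions}(e), and so it is given by a closed equivalence $e \colon Ea \simeq Ea$ of $T$.
  Apply \cref{completions}(a) and \cref{existence} to the global element $\iG(e\,t)$.
  We obtain a closed term $t_0$ of $a$ in $\HoTT$ and a global path $f(t_0) \sim \iG(e\,t)$.
  This restricts under $\syn$ to a path $e(Et_0) \sim e(t)$ in $T$.
  Since $e$ is an equivalence, $Et_0$ is identified with $t$.
\end{proof}

\begin{corollary}
  \label{comparison}
  For every morphism $\Phi \to \Phi'$ of consistent interval theories, all four maps in the square
  \[
    \begin{array}{ccc}
      \Synt{\CTT[\Phi]} & \longrightarrow & \Synt{\CTT[\Phi']} \\
      \big\downarrow & & \big\downarrow \\
      \Synt{\CTT_s[\Phi]} & \longrightarrow & \Synt{\CTT_s[\Phi']}
    \end{array}
  \]
  are weak equivalences.
\end{corollary}
\begin{proof}
  Each map commutes with $E$.
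  Apply \cref{conservativity} and 2-out-of-3.
\end{proof}

When $\Phi$ is self-dual and $\Phi'$ is its extension by a reversal, the top map is Cavallo and Sattler's comparison \cite[\S6]{cs26}, under our conventions for cofibrations.

\begin{remark}
  \label{conventions}
  The opaque theory exactly as listed in \cite{cs26} maps into ours, compatibly with $E$.
  So any type of $\HoTT$ inhabited in that theory is inhabited in $\HoTT$, for every consistent $\Phi$.

  Moreover, our proof for opaque theories uses the symbol $\forall$ only to know that $\Cof$ is closed under quantification over $\II$.
  For the cartesian and distributive lattice interval theories, with or without a reversal, this holds without the symbol.
  Indeed, two terms agree at a fresh variable $i$ exactly when they agree at $i = 0$ and $i = 1$ or, in the De Morgan case, when they agree at the four assignments of $0$ and $1$ to the pair $(i,\lnot i)$.
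  For these interval theories, \cref{conservativity} therefore also holds for the opaque theory without $\forall$.
\end{remark}

\section{Interpreting strict cubical type theory in spaces}
\label{sec:spaces}

The constructions of \S\S\ref{sec:definable}--\ref{sec:inductive} use the initiality of $\cM$ only to attach the cubical objects to $\cC$.
If we leave these objects out, we can start from any model.

\begin{theorem}
  \label{models}
  Let $\cM$ be a democratic model of $\HoTT$ and $\Phi$ a consistent interval theory.
  There are a model $\cN$ of $\CTT_s[\Phi]$, with heart $\cN^\heartsuit$, and weak equivalences $\cM \leftarrow \cP \to \cN^\heartsuit$ of democratic models of $\HoTT$.
\end{theorem}
\begin{proof}
  Let $\cC$ be the product of $\square$ with the category of contexts of $\cM$, and choose $\Set_0$ large enough for $\cC$, $\Ty$, and $\Tm$.
  \Cref{topos} holds with $\syn = \bot$ and $\Cof = \Omega$, and all conditions under $\syn$ are vacuous.
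  We obtain interpretations $\iY$, $\iG$, and $\iS$ as in \cref{interpretations}.
  Let $\cN$ be the model determined by $\iG$, and let $\cP$ be the heart of the model determined by $\iS$.
  The heart of the model determined by $\iY$ is equivalent to $\cM$, because sending $\Gamma$ to the presheaf represented by $\Gamma$ and the empty shape is fully faithful and preserves types, terms, and context extension.
  We identify the two, so that the projections of spans give morphisms $\cM \leftarrow \cP \to \cN^\heartsuit$.

  We check the hypothesis of \cref{closed-lifting} for each of them.
  A closed type $a$ of $\cM$ is related to a representative of $\widehat{a}$ in $\Ty^*$, which exists by \cref{glued-universe}.
  For any global correspondence on $a$, with completion $f$, a closed term $t$ of $a$ is related to $f(t)$.
  In the other direction, a closed type of $\cN$ is definable, so by \cref{existence} it is related to a closed type of $\cM$.
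  For any global correspondence, a closed term of $\cN$ is related to a closed term of $\cM$, by \cref{completions}(a) and \cref{existence}.
\end{proof}

The contexts of a democratic model form a fibration category \cite{kl}, which presents an $(\infty,1)$-category.
The \emph{homotopy theory} of a model is the one presented in this way by its heart.
A weak equivalence induces an exact functor that is an equivalence on homotopy categories \cite[\S3]{kl}, and hence an equivalence of $(\infty,1)$-categories \cite{szumilo,cisinski}.

\begin{corollary}
  For every consistent interval theory, strict cubical type theory with one universe and suspensions has a model whose homotopy theory is that of small $\infty$-groupoids.
  In particular, this holds for the theory of De Morgan algebras.
\end{corollary}
\begin{proof}
  Cavallo and Sattler's model in cubical sets with one connection interprets $\HoTT$ with these type formers.
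  Its homotopy theory is classically that of $\infty$-groupoids \cite[Theorems 4.34 and 7.8]{cs25}; see also \cite[\S7]{cs26}.
  Apply \cref{models} to its heart.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abcfhl}
C.~Angiuli, G.~Brunerie, T.~Coquand, R.~Harper, K.-B.~Hou (Favonia), and D.~R. Licata.
Syntax and models of Cartesian cubical type theory.
\emph{Mathematical Structures in Computer Science}, 31(4):424--468, 2021.

\bibitem{afh}
C.~Angiuli, K.-B.~Hou (Favonia), and R.~Harper.
Cartesian cubical computational type theory: Constructive reasoning with paths and equalities.
In \emph{CSL}, 2018.

\bibitem{accrs}
S.~Awodey, E.~Cavallo, T.~Coquand, E.~Riehl, and C.~Sattler.
The equivariant model structure on cartesian cubical sets.
Preprint, 2024.

\bibitem{ags}
S.~Awodey, N.~Gambino, and K.~Sojakova.
Homotopy-initial algebras in type theory.
\emph{Journal of the ACM}, 63(6), 2017.

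\bibitem{bocquet-rezk}
R.~Bocquet.
Strict Rezk completions of models of HoTT and homotopy canonicity.
Preprint, 2023.

\bibitem{bocquet-coh}
R.~Bocquet.
Towards coherence theorems for equational extensions of type theories.
arXiv:2304.10343, 2023.

\bibitem{bks}
R.~Bocquet, A.~Kaposi, and C.~Sattler.
Relative induction principles for type theories.
arXiv:2102.11649, 2021.

\bibitem{ch}
E.~Cavallo and R.~Harper.
Higher inductive types in cubical computational type theory.
\emph{Proceedings of the ACM on Programming Languages}, 3(POPL), 2019.

\bibitem{cs25}
E.~Cavallo and C.~Sattler.
Relative elegance and cartesian cubes with one connection.
\emph{Canadian Journal of Mathematics}, 2025.

\bibitem{cs26}
E.~Cavallo and C.~Sattler.
Eliminating reversals from cubical type theories.
In \emph{LICS}, 2026. arXiv:2605.15080.

\bibitem{cisinski}
D.-C. Cisinski.
\emph{Higher Categories and Homotopical Algebra}.
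Cambridge University Press, 2019.

\bibitem{cchm}
C.~Cohen, T.~Coquand, S.~Huber, and A.~M\"ortberg.
Cubical type theory: A constructive interpretation of the univalence axiom.
In \emph{TYPES 2015}, LIPIcs 69, 2018.

\bibitem{chs26}
T.~Coquand, J.~H\"ofer, and C.~Sattler.
Constructive higher sheaf models with applications to synthetic mathematics.
In \emph{LICS}, 2026. Extended version: arXiv:2605.15126.

\bibitem{chm}
T.~Coquand, S.~Huber, and A.~M\"ortberg.
On higher inductive types in cubical type theory.
In \emph{LICS}, 2018.

\bibitem{chs}
T.~Coquand, S.~Huber, and C.~Sattler.
Canonicity and homotopy canonicity for cubical type theory.
\emph{Logical Methods in Computer Science}, 18(1), 2022.

\bibitem{gss}
D.~Gratzer, M.~Shulman, and J.~Sterling.
Strict universes for Grothendieck topoi.
Preprint, 2022.

\bibitem{kl}
K.~Kapulkin and P.~L. Lumsdaine.
The homotopy theory of type theories.
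\emph{Advances in Mathematics}, 337:1--38, 2018.

\bibitem{kraus}
N.~Kraus.
Extension types for free.
arXiv:2607.27387, 2026.

\bibitem{lops}
D.~R. Licata, I.~Orton, A.~M. Pitts, and B.~Spitters.
Internal universes in models of homotopy type theory.
In \emph{FSCD}, 2018.

\bibitem{op}
I.~Orton and A.~M. Pitts.
Axioms for modelling cubical type theory in a topos.
\emph{Logical Methods in Computer Science}, 14(4), 2018.

\bibitem{rss}
E.~Rijke, M.~Shulman, and B.~Spitters.
Modalities in homotopy type theory.
\emph{Logical Methods in Computer Science}, 16(1), 2020.

\bibitem{sattler}
C.~Sattler.
A constructive $\infty$-groupoid model of homotopy type theory.
Talk at TYPES, 2025.

\bibitem{sojakova}
K.~Sojakova.
Higher inductive types as homotopy-initial algebras.
In \emph{POPL}, 2015.

\bibitem{sa}
J.~Sterling and C.~Angiuli.
Normalization for cubical type theory.
In \emph{LICS}, 2021.

\bibitem{swan}
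A.~Swan.
An algebraic weak factorisation system on 01-substitution sets: A constructive proof.
\emph{Journal of Logic and Analysis}, 8, 2016.

\bibitem{su}
A.~Swan and T.~Uemura.
On Church's thesis in cubical assemblies.
\emph{Mathematical Structures in Computer Science}, 31(10), 2021.

\bibitem{szumilo}
K.~Szumi{\l}o.
Homotopy theory of cofibration categories.
\emph{Homology, Homotopy and Applications}, 18(2), 2016.

\bibitem{tts}
N.~Tabareau, \'E.~Tanter, and M.~Sozeau.
The marriage of univalence and parametricity.
\emph{Journal of the ACM}, 68(1), 2021.

\bibitem{uemura}
T.~Uemura.
\emph{Abstract and Concrete Type Theories}.
PhD thesis, Universiteit van Amsterdam, 2021.

\bibitem{hott}
The Univalent Foundations Program.
\emph{Homotopy Type Theory: Univalent Foundations of Mathematics}.
Institute for Advanced Study, 2013.

\bibitem{vma}
A.~Vezzosi, A.~M\"ortberg, and A.~Abel.
Cubical Agda: A dependently typed programming language with univalence and higher inductive types.
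\emph{Journal of Functional Programming}, 31, 2021.

\end{thebibliography}

\end{document}
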